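# Uniform expansion on U(1)-character varieties and polynomial weak mixing of rational billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arana-Herrera, Chaika and Forni determined which translation surfaces are weakly mixing in almost every direction. We determine which are weakly mixing at a polynomial rate: exactly those whose tautological plane satisfies a Diophantine condition. They include all non-arithmetic Veech surfaces and the unfoldings of all but four rational triangles.

**Contents.** Introduction. 1. Background. 2. Uniform expansion at the trivial representation. 3. Integral classes near the tautological plane. 4. Escape from the trivial representation. 5. Twisted ergodic integrals. 6. Rational billiards. Appendix A. Returns of vertical segments.

## Introduction

A translation surface $(X,\omega)$ carries a linear flow $\phi^\theta_t$ in each direction $\theta$, and these flows describe the billiard in any rational polygon. They are never mixing (Katok [Ka]). For almost every $\theta$ they are uniquely ergodic (Kerckhoff–Masur–Smillie [KMS]), with a power saving (Athreya–Forni [AtF]). Weak mixing was proved by Avila–Forni [AF] for almost every surface of genus at least two, and by Avila–Delecroix [AD] for almost every direction on a non-arithmetic Veech surface.

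In general the answer depends on the *tautological plane*
$$E=\mathbb R\,[\operatorname{Re}\omega]+\mathbb R\,[\operatorname{Im}\omega]\subset H^1(X;\mathbb R).$$
Arana-Herrera, Chaika and Forni [ACF] settled a conjecture of Gutkin by proving the following.

**Theorem ([ACF]).** *The flow $\phi^\theta$ is weakly mixing for almost every $\theta$ if and only if $E$ contains no nonzero integral class.*

This theorem gives no rate. Polynomial rates were obtained for almost every surface by Bufetov–Solomyak [BS1, BS2] and Forni [Fo2], and for typical interval exchanges by Avila–Forni–Safaee [AFS]. Those arguments vary the surface, so they do not apply to a given billiard table. We know of no earlier polynomial rate for almost every direction even in the regular pentagon.

We solve this problem for every surface. Fix a norm on $H^1(X;\mathbb R)$, and call $(X,\omega)$ *Diophantine* if there are $c>0$ and $S_0\ge1$ such that
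$$\operatorname{dist}(m,E)\ge c\,\|m\|^{-S_0}\qquad\text{for all nonzero } m\in H^1(X;\mathbb Z).$$
Let $\|f\|_{\rm Lip}$ denote the supremum norm of $f$ plus its Lipschitz constant in the flat metric.

**Theorem 0.1.** *For a translation surface $(X,\omega)$ the following are equivalent.*

1. *$(X,\omega)$ is Diophantine.*
2. *There is $\alpha>0$ such that, for all $\theta$ outside a set of Hausdorff dimension less than one,*
$$\Big|\frac1Y\int_0^Y e^{-2\pi i\xi t}f(\phi^\theta_tp)\,dt\Big|\le C_\theta\|f\|_{\rm Lip}\,Y^{-\alpha}\tag{0.1}$$
*for all $Y\ge1$, all $\xi\in\mathbb R$, all Lipschitz $f$ of mean zero, and all $p$ whose forward orbit avoids the singularities.*
3. *For at least one $\theta$ there are $C,\alpha>0$ such that, for all $Y\geq1$ and all Lipschitz $f$ of mean zero,*
$$\frac1Y\int_0^Y|\langle f\circ\phi^\theta_t,f\rangle|^2dt\le C\|f\|_{\rm Lip}^4\,Y^{-\alpha}.\tag{0.2}$$

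In every direction where (0.1) holds, so does (0.2), and the spectral measure of $f$ is uniformly $2\alpha$-Hölder. In particular, the non-weakly mixing directions of a Diophantine surface have Hausdorff dimension less than one. For Veech surfaces this last statement is due to [AD].

For most billiards the Diophantine condition follows from the angles alone.

**Theorem 0.2.** *The estimates of Theorem 0.1(2) hold for:*

1. *the unfolding of every rational polygon whose angles are neither all multiples of $\pi/4$ nor all multiples of $\pi/6$;*
2. *every non-arithmetic Veech surface, in particular the unfolding of the regular $n$-gon for $n\ne3,4,6$;*
3. *every surface with algebraic periods which is weakly mixing in almost every direction.*

*On the other hand, a Baire generic L-shaped table is weakly mixing in almost every direction and satisfies (0.2) in none.*

The method starts from an idea of Forni, Goldman, Lawton and Matheus [FGLM]. At a representation fixed by the monodromy, the derivative of the action on a character variety is a variation of Hodge structure. Its second fundamental form, together with Filip's work on zero exponents, can then be used to prove *uniform expansion* at that representation. They carry this out at special $\mathsf{SU}(2)$-representations on two Veech surfaces. We do it at the trivial $\mathsf U(1)$-representation over an arbitrary orbit closure. By Veech's criterion [V1], eigenvalues come from characters attracted to this point.

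For a rate, we must show that all frequencies spend a definite proportion of time away from the trivial representation. Counting frequencies by their rare jumps between lattice points is the Erdős–Kahane argument, used in [BS1, BS2]. On a fixed surface there is a new difficulty. Modulo $E$ the integral classes can be dense, so one jump may land arbitrarily close to zero and cancel all earlier expansion. The main new step is a function that anticipates these landings at all scales (Section 3). It is a Margulis function, built in the spirit of Eskin–Margulis [EMa].

## 1. Background

### 1.1. Translation surfaces

All surfaces have area one. Put
$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},$$
and let $r_\theta$ be the rotation by $\theta$. The surfaces $A\omega$, for $A\in\mathsf{SL}(2,\mathbb R)$, have the same underlying topological surface and the same plane $E$. Let $H_0$ be the symplectic complement of $E$. We write $v=v^E+\bar v$ according to $H^1(X;\mathbb R)=E\oplus H_0$.

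By [EM, EMM], the orbit closure $\mathcal M$ of $\omega$ is an affine invariant manifold with an ergodic invariant probability measure $\nu$. Its self-intersection locus is closed, invariant and null. The sets $G$, $K$ and $K'$ below are taken in the complement of this locus.

### 1.2. The $\mathsf U(1)$-character variety

The $\mathsf U(1)$-character variety of $X$ is the torus $H^1(X;\mathbb R)/H^1(X;\mathbb Z)$. The trivial representation is fixed by the monodromy, and the tangent cocycle there is the Kontsevich–Zorich cocycle. A frequency $\xi$ of the vertical flow of $u_s\omega$ determines the character $\xi\operatorname{Im}\omega$, which does not depend on $s$.

Let $\|\cdot\|_{\omega'}$ be the Hodge norm at $\omega'$, extended to tensor and exterior powers. We abbreviate $\|\cdot\|_{A\omega}$ to $\|\cdot\|_A$. The splitting $E\oplus H_0$ is orthogonal, and $\operatorname{Re}\omega',\operatorname{Im}\omega'$ is an orthonormal basis of $E$. The intersection form satisfies $|v\cdot w|\le\|v\|\|w\|$.

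Let $\operatorname{sys}(\omega')$ be the length of the shortest saddle connection. Every nonzero integral class satisfies
$$\|m\|_{\omega'}\ge\operatorname{sys}(\omega').\tag{1.1}$$
Indeed, almost every fiber of the harmonic map $X\to\mathbb R/\mathbb Z$ in the class $m$ contains an essential closed curve. Now apply the coarea formula and Cauchy–Schwarz.

### 1.3. Variation of the Hodge norm

Forni's formulas express the first and second variations of the Hodge norm through the second fundamental form ([Fo1, §§2, 5]; see also [FMZ]). We use three consequences.

- **(H1)** $\|A\|^{-1}\|v\|_{\omega'}\le\|v\|_{A\omega'}\le\|A\|\,\|v\|_{\omega'}$.
- **(H2)** There is a continuous function $\kappa<1$ on the stratum such that $\big|\frac d{dt}\log\|v\|_{g_t\omega'}\big|\le\kappa(g_t\omega')$ for nonzero $v\in H_0$.
- **(H3)** For $v\ne0$, the function $U=\log\|v\|$ is real analytic on each Teichmüller disc, and $\Delta U\ge2|\nabla U|^2$ in curvature $-4$.

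### 1.4. Lyapunov exponents

Let $W$ be the real bundle spanned by the Galois conjugates of the projection of $T\mathcal M$ to absolute cohomology.

**Theorem 1.1** (Wright [Wr, Theorem 1.5], Filip [Fi, §1]). *The bundle $W$ is flat, is defined over $\mathbb Q$, and contains $E$. The Kontsevich–Zorich cocycle has no zero exponent on $W$ with respect to $\nu$.*

Put $W_0=W\cap H_0$ and $\Lambda=W\cap H^1(X;\mathbb Z)$. Both are constant along the orbit of $\omega$. If $\omega$ is Diophantine, then $W_0\neq0$.

### 1.5. The Teichmüller flow

**Theorem 1.2** ([AAEKMU, Theorem 1.1]). *Let $\psi\in C_c(\mathcal M)$ and $\varepsilon>0$. The set of $s\in[0,1)$ such that*
$$\limsup_{T\to\infty}\Big|\frac1T\int_0^T\psi(g_\tau u_s\omega)\,d\tau-\int\psi\,d\nu\Big|\ge\varepsilon$$
*has Hausdorff dimension less than one.*

The reference uses $r_\theta$ in place of $u_s$. The two forms are equivalent, because $u_s=p_sr_{\theta(s)}$ with $p_s$ lower triangular, and $g_\tau p_sg_{-\tau}$ converges to a diagonal matrix.

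We also use the integrability of $1/\operatorname{sys}$ (Eskin–Masur [EMs, §5]), which gives
$$\nu\{\operatorname{sys}<r\}\le Cr.\tag{1.2}$$

## 2. Uniform expansion at the trivial representation

This section shows that every vector grows in most directions. Related estimates appear in Chaika–Eskin [CE]. Throughout Sections 2–4 we assume that $\omega$ is Diophantine.

### 2.1. Expansion on circles

**Proposition 2.1.** *There is $\lambda>0$ with the following property. Given $\varepsilon>0$ and $L$, let $G$ be the set of $\omega'\in\mathcal M$ such that*
$$\operatorname{Prob}_\theta\big(\|v\|_{g_Lr_\theta\omega'}\le e^{2\lambda L}\|v\|_{\omega'}\big)<\varepsilon$$
*for every nonzero $v$ in $E$, in $W_0$, or in $E\otimes W_0$. Then $G$ is open, and $\nu(G)>1-\varepsilon$ for all large $L$.*

*Proof.* The probability is upper semicontinuous in $(\omega',v)$, and unit spheres are compact. So $G$ is open. We treat the three spaces in turn.

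*The space $W_0$.* Define
$$c(\omega')=\min_{v\in W_0,\ \|v\|_{\omega'}=1}\ \frac1{2\pi}\int_0^{2\pi}\log\|v\|_{g_1r_\theta\omega'}\,d\theta .$$
By (H3), $c\ge0$. If $c(\omega')=0$, then $\log\|v\|$ is harmonic on a ball for some $v$. By (H3) it is constant on that ball, and hence on the whole disc. Theorem 1.1 and Oseledets' theorem exclude this for almost every $\omega'$. Thus $\lambda_0=\int c\,d\nu>0$.

Let $B_n=g_1r_{\theta_n}\cdots g_1r_{\theta_1}$, with independent uniform angles. The Markov chain $B_n\omega'$ is stationary and ergodic for $\nu$, because its steps generate $\mathsf{SL}(2,\mathbb R)$. So for large $L$, and $\omega'$ outside a set of small measure, the inequalities
$$\sum_{j<n}c(B_j\omega')\ge\tfrac34\lambda_0n\qquad(n\ge L)$$
all hold with probability close to one.

The increments of $\log\|v\|_{B_n\omega'}$ are bounded by $1$, and their conditional means are at least $c(B_n\omega')$. By Azuma's inequality, for each unit vector $v$ we have
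$$\log\|v\|_{B_n\omega'}\ge\tfrac12\lambda_0n\qquad(n\ge L)$$
with probability close to one, uniformly in $v$.

Stop at the first $n$ with $\log\|B_n\|\ge L$. Then $n\ge L$ and $B_n=r_\varphi g_{L'}r_\theta$ with $L\le L'\le L+1$. By rotation invariance, $\theta$ is uniform modulo $\pi$. Hence $\log\|v\|_{g_Lr_\theta\omega'}\ge\frac12\lambda_0L-1$ with probability close to one.

*The space $E\otimes W_0$.* Let $v(\theta)\in W_0$ be the coefficient of $\operatorname{Im}(r_\theta\omega')$ when $v$ is expanded in the basis $\operatorname{Re}(r_\theta\omega'),\operatorname{Im}(r_\theta\omega')$ of $E$. By (H2),
$$\|v\|_{g_Lr_\theta\omega'}\ge\|v(\theta)\|_{\omega'}\exp\int_0^L\big(1-\kappa(g_\tau r_\theta\omega')\big)\,d\tau.$$
The function $\|v(\theta)\|_{\omega'}^2$ is a nonnegative quadratic form in $(\cos\theta,\sin\theta)$ with trace $\|v\|_{\omega'}^2$. So $\|v(\theta)\|_{\omega'}\ge\|v\|_{\omega'}/L$ with probability $1-O(1/L)$. By the ergodic theorem, the integral divided by $L$ converges in $(\nu\times d\theta)$-measure to $\lambda_1=\int(1-\kappa)\,d\nu>0$.

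*The space $E$.* Here $\|v\|_{g_Lr_\theta\omega'}\ge e^L|\cos(\theta-\theta_v)|\,\|v\|_{\omega'}$ for some $\theta_v$.

Any $\lambda<\frac14\min(\lambda_0,\lambda_1,1)$ therefore works. ∎

### 2.2. The binary random walk

Let $\tau_0=\frac12\log2$. For $s\in[0,1)$, let $[s]_j$ be its truncation to $j$ binary digits, and put $D_j=g_{j\tau_0}u_{[s]_j}$. Then
$$g_\tau u_s=g_{\tau-j\tau_0}\,u_{s'}\,D_j\qquad\text{for some } s'\in[0,1).\tag{2.1}$$

Let $L=\ell\tau_0$ with $\ell\in\mathbb N$, and let $s$ be uniformly distributed. Then $D_{j+\ell}=g_Lu_\sigma D_j$, where $\sigma$ is uniform on $2^{-\ell}\{0,\dots,2^\ell-1\}$ and independent of the first $j$ digits. We call $g_Lu_\sigma$ a *step*. Its norm is at most
$$P=2e^L.$$

**Corollary 2.2.** *There is an absolute constant $C_1$ such that, for each $\varepsilon>0$ and all large $\ell$, some compact set $K\subset\mathcal M$ has these properties.*

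*(a) If $\omega'\in K$ and $v\ne0$ lies in $E$, $W_0$ or $E\otimes W_0$, then*
$$\operatorname{Prob}_\sigma\big(\|v\|_{g_Lu_\sigma\omega'}<e^{\lambda L}\|v\|_{\omega'}\big)\le C_1\varepsilon.$$

*(b) For $s$ outside a set of dimension less than one and all large $J$, we have $D_j\omega\in K$ for at least $(1-2\varepsilon)J$ indices $j<J$.*

*Proof.* Choose $\psi\in C_c(G)$ with $0\le\psi\le1$ and $\int\psi\,d\nu>1-\varepsilon$. Let
$$\mathcal B=\{g_\tau u_{s'}:0\le\tau\le\tau_0,\ 0\le s'\le1\},\qquad K=\mathcal B^{-1}\operatorname{supp}\psi.$$
Then (b) follows from (2.1) and Theorem 1.2.

For (a), take $h\in\mathcal B$ with $h\omega'\in G$. For $\sigma\in[0,1]$ write $u_\sigma h^{-1}=p\,r_{\theta(\sigma)}$ with $p$ lower triangular. The matrix $g_Lpg_{-L}$ is uniformly bounded, and $|\theta'(\sigma)|$ is bounded below. Thus Proposition 2.1 transfers to Lebesgue-random $\sigma$, with a bounded loss in both the norm and the probability. Rounding $\sigma$ to $\ell$ digits changes the norm by a bounded factor. For large $L$ these factors are absorbed in passing from $e^{2\lambda L}$ to $e^{\lambda L}$. ∎

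## 3. Integral classes near the tautological plane

We now construct a function of a surface and an integral class $m$. It decreases on average when $\bar m$ is small, and it changes by a controlled factor when a short integral class is added to $m$.

### 3.1. Separated families

A *family* consists of a countable set $I$, an exponent $S\ge2$, *distances* $\delta_i>0$ and *heights* $h_i\ge1$, for $i\in I$. It is *$\eta$-separated* if
$$\max(\delta_i,\delta_{i'})\ge\eta\,\max(h_i,h_{i'})^{1-S}\qquad(i\ne i').$$
Given $a>0$, put
$$\varphi_i=(\delta_ih_i^S)^{-a},\qquad F=\sum_{j\ge0}2^{-j}\sup\{\delta_i^{-a}:h_i^{aS}\le2^j\},$$
where $\sup\emptyset=0$. Primes will denote a second family with the same $I$ and $S$.

**Lemma 3.1.**

*(a) $\frac12\sup_i\varphi_i\le F\le2\sum_i\varphi_i$.*

*(b) If $\delta_i\ge\eta h_i^{1-S}$ for all $i$, then $F\le C_S\,\eta^{-a}$.*

*(c) If $Q\ge1$, $\delta_i'\ge\delta_i/Q$ and $h_i'\ge h_i/Q$ for all $i$, then $F'\le2Q^{a(1+S)}F$.*

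*(d) Suppose the first family is $\eta$-separated. Suppose the second is random, always satisfies the hypothesis of (c), and has $\mathbb E\varphi_i'\le\varphi_i/100$ for all $i$. Then*
$$\mathbb EF'\le F/25+4C_SQ^{a(1+S)}\eta^{-a}.$$

*Proof.* Let $j(i)$ be the least $j\ge0$ with $h_i^{aS}\le2^j$. Then
$$\tfrac12\varphi_i\le2^{-j(i)}\delta_i^{-a}\le\varphi_i,\tag{3.1}$$
which gives (a). In (b), the $j$-th term of $F$ is at most $2^{-j/S}\eta^{-a}$. For (c), shift $j$ by the least integer $j_0\geq0$ with $2^{j_0}\ge Q^{aS}$.

For (d), put $q=2^{1/(aS)}$, so that $h_i\le q^{j(i)}\le qh_i$. Call $i$ *exceptional* if $\delta_i<\eta(qh_i)^{1-S}$. By separation, distinct exceptional indices have distinct values of $j(i)$. By (3.1), the sum of $\varphi_i$ over the exceptional indices is therefore at most $2F$. By (a), they contribute at most $4F/100$ to $\mathbb EF'$.

The remaining indices satisfy (b) with $\eta q^{1-S}$ in place of $\eta$, and $q^{a(S-1)}\le2$. Applying (c) to them gives the second term. ∎

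### 3.2. Planes, vectors and translates

Put $S_1=S_0+1$, $S_2=2S_1+2$ and $S_3=S_2+1$. For each $A\in\mathsf{SL}(2,\mathbb R)$ we define three families, with these exponents, using the norm $\|\cdot\|_A$.

*Planes.* For a primitive sublattice of $\Lambda$ of rank two, let $w$ be the wedge of a basis. Decompose
$$w=d\,\operatorname{Re}\omega\wedge\operatorname{Im}\omega+w^{\rm mix}+\bar w,\qquad w^{\rm mix}\in E\otimes W_0,\quad\bar w\in\wedge^2W_0 .$$
The number $|d|$ does not depend on $A$. The family $I_1$ consists of the sublattices with $|d|\ge\frac12$, with
$$\delta=\|w^{\rm mix}\|,\qquad h=\max(1,|d|).$$
Such a plane is the graph of a linear map $T:E\to W_0$, whose Hilbert–Schmidt norm is $\delta/|d|$. Hence
$$\|T\|\le2\delta,\qquad\|\bar w\|\le2\delta^2.\tag{3.2}$$

*Vectors.* The family $I_2$ consists of the primitive vectors $k\in\Lambda$ up to sign, with
$$\delta=\|\bar k\|,\qquad h=\max(1,\|k^E\|).$$

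*Translates.* For $m\in\Lambda$, the family $I_3(m)$ consists of all nonzero $k\in\Lambda$, with
$$\delta=\|\bar k\|,\qquad h=\max(1,\|(k-m)^E\|).$$

Write $F_1(A)$, $F_2(A)$ and $F_3(A,m)$ for the associated functions.

**Lemma 3.2.** *All the distances are positive, and $F_1,F_2,F_3$ are finite.*

*Proof.* By (H1) and Lemma 3.1(b),(c), it suffices to prove $\delta\ge c'h^{-S_0}$ in each family when $A$ is the identity. We may assume $\delta\le1$. For $I_2$ and $I_3(m)$ this is the Diophantine condition, with $c'$ depending on $m$.

For $I_1$, (3.2) gives $\|w\|\le4h$. By Minkowski's theorem the sublattice contains $k\ne0$ with $\|k\|\le4\sqrt h$, and then $\|\bar k\|\le8\delta\sqrt h$. The Diophantine condition gives $\delta\ge c'h^{-(S_0+1)/2}\ge c'h^{-S_0}$. ∎

For $l=1,2$, let $\eta_l=\min\big(1,\inf_{I_l}\delta h^{S_l}\big)$. By Lemma 3.1(a),
$$\eta_l^{-a}\le1+2F_l.\tag{3.3}$$

**Lemma 3.3.** *For each compact $K\subset\mathcal M$ there is $c>0$ such that, whenever $A\omega\in K$, the family $I_1$ is $c$-separated, $I_2$ is $c\eta_1$-separated, and every $I_3(m)$ is $c\eta_2$-separated.*

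*Proof.* Let $c_0\in(0,1]$ be a lower bound, over $K$, for the norms of nonzero elements of $\Lambda$, $\wedge^2\Lambda$ and $\wedge^2(\wedge^2\Lambda)$. Take two distinct members of one family, with distances at most $\delta\le1$ and heights at most $h$.

For $I_1$, (3.2) shows that $w$ and $w'$ each lie within $3\delta$ of $\wedge^2E$. Their wedge in $\wedge^2(\wedge^2\Lambda)$ is nonzero and has norm at most $15h\delta$. So $\delta\ge c_0/(15h)$.

For $I_2$, we may assume $\delta\le c_0/(10h)$. The vectors $k,k'$ are independent, so $k\wedge k'$ is a nonzero integral multiple of the wedge $w$ of a primitive sublattice. Thus
$$|d|\le h^2,\qquad\|w^{\rm mix}\|\le2h\delta,\qquad\|\bar w\|\le\delta^2 .$$
The intersection form takes an integer value on $w$, and this value is within $\delta^2$ of $d$. If $|d|<\frac12$, the integer is zero. Then $\|w\|\le2\delta^2+2h\delta<c_0$, which is impossible. So the sublattice belongs to $I_1$, and $2h\delta\ge\eta_1h^{-2S_1}$.

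For $I_3(m)$, the difference $k-k'$ is a nonzero multiple of a member of $I_2$ with distance at most $2\delta$ and height at most $2h$. So $2\delta\ge\eta_2(2h)^{-S_2}$. ∎

### 3.3. The drift inequality

**Proposition 3.4.** *There are constants $\Theta,C_2\ge2$ and $\varepsilon,\varepsilon_*>0$ with $(8\Theta)^{4\varepsilon}\le2$, a pair $\ell,K$ given by Corollary 2.2 for this $\varepsilon$, and a function $F:\mathsf{SL}(2,\mathbb R)\times\Lambda\to[1,\infty)$, such that:*

*(i) $F(g_Lu_\sigma A,m)\le\Theta F(A,m)$ for every step;*

*(ii) $F(A,m')\le(2+\|m'-m\|_A)^{C_2}F(A,m)$;*

*(iii) if $A\omega\in K$, $m\ne0$ and $\|\bar m\|_A\le\varepsilon_*$, then $\mathbb E_\sigma F(g_Lu_\sigma A,m)\le\frac18F(A,m)$.*

*Proof.* Choose $\beta$ with $e^{-\lambda\beta}\le1/200$, and put $\Theta=2e^{4\beta(1+S_3)}$. Next choose $\varepsilon$ with $2C_1\varepsilon\Theta\le1/200$ and $(8\Theta)^{4\varepsilon}\le2$. Then choose $\ell$ and $K$, with $L\ge1$. Finally put $a=\beta/L$.

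By (H1), a step changes every distance and height by a factor of at most $Q=P^2\le e^{4L}$. Thus $2Q^{a(1+S_l)}\le\Theta$ for $l=1,2,3$.

Suppose $A\omega\in K$, and fix a member $i$ of one of the families. Its distance is the norm of a fixed vector of $W_0$ or $E\otimes W_0$. Its height is either constant, or the maximum of $1$ and the norm of a fixed vector of $E$. By Corollary 2.2(a), with probability at least $1-2C_1\varepsilon$ the step multiplies the distance by at least $e^{\lambda L}$ and does not decrease the height. Hence
$$\mathbb E\varphi_i'\le\big(e^{-\lambda\beta}+2C_1\varepsilon\Theta\big)\varphi_i\le\varphi_i/100 .$$

Set $F_0=0$. Lemmas 3.1(d) and 3.3, together with (3.3), give a constant $C\ge1$ independent of $A$ and $m$ such that
$$\mathbb EF_l'\le F_l/25+C(1+F_{l-1})\qquad(l=1,2,3).$$
Define
$$F=1+F_3+25C\,F_2+(25C)^2F_1.$$
Adding the three inequalities gives $\mathbb EF'\le\frac2{25}F+C'$ for a constant $C'$.

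If $m\ne0$, the member $k=m$ of $I_3(m)$ has height one, so $F\ge\|\bar m\|_A^{-a}$. This proves (iii) when $\varepsilon_*$ is small enough.

Statement (i) follows from Lemma 3.1(c). So does (ii), since replacing $m$ by $m'$ changes the heights in $I_3$ by a factor of at most $1+\|m'-m\|_A$. ∎

## 4. Escape from the trivial representation

The drift inequality now yields a statement about all frequencies at once. Distances in this section are measured in the Hodge norm.

**Theorem 4.1.** *There are $\gamma_1,\varepsilon_1>0$ such that the following holds for all $s\in[0,1)$ outside a set of Hausdorff dimension less than one. For all large $T$ and all $\xi$ with $e^{-\gamma_1T}\le|\xi|\le e^{\gamma_1T}$,*
$$\operatorname{Leb}\big\{\tau\in[0,T]:\operatorname{dist}_{g_\tau u_s\omega}(\xi\operatorname{Im}\omega,\Lambda)\ge\varepsilon_1\big\}\ge\gamma_1T .$$

We keep the constants of Proposition 3.4. Let $b$ be the rank of $\Lambda$. Let $r>0$ be small, to be fixed below, and put $\gamma=\sqrt r\le\varepsilon$. Given a *phase* $j_0\in\{0,\dots,\ell-1\}$, write
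$$A_n=D_{j_0+n\ell},\qquad t_n=(j_0+n\ell)\tau_0\in[nL,(n+1)L).$$

### 4.1. Codes

Fix $N$, and let $\mathcal N\subset\{1,\dots,N\}$ omit at most $\gamma N$ elements. A *jump time* is an $n\in\mathcal N$ with $n-1\notin\mathcal N$. At a jump time put $R_n=P^{\,n-n^-}$, where $n^-$ is the preceding element of $\mathcal N$. At the first element of $\mathcal N$, put instead $R_n=e^{\gamma NL}P^{\,n+1}$. There are at most $\gamma N+1$ jump times, and
$$\prod R_n\le e^{\gamma NL}P^{\,2\gamma N+2}.\tag{4.1}$$

A *code* is such a set $\mathcal N$, together with an integer $1\le\iota_n\le(3R_n/r)^b$ for each jump time. A code determines a sequence $m_n\in\Lambda$ as follows. Start with $m_0=0$, and put $m_n=m_{n-1}$ unless $n$ is a jump time. At a jump time, list the vectors of $\Lambda$ with $\|\cdot\|_{A_n}\le R_n$ in a fixed order, and add the $\iota_n$-th one. Add zero if the list is too short.

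The class $m_n$ depends only on the first $j_0+n\ell$ digits of $s$. Call $n<N$ *contracting* if $(A_n,m_n)$ satisfies the hypotheses of Proposition 3.4(iii). Let $Z_{N,j_0}$ be the set of $s$ for which some code has at least $(1-4\varepsilon)N$ contracting times.

**Lemma 4.2.** *If $r$ is small enough, then $\operatorname{Leb}(Z_{N,j_0})\le C2^{-N}$.*

*Proof.* Fix a code. Put $c_n=\frac18$ at contracting times and $c_n=\Theta$ otherwise. Put $J_n=(2+R_n)^{C_2}$ at jump times and $J_n=1$ otherwise. By Proposition 3.4,
$$F(A_n,m_n)\prod_{j<n}c_j^{-1}\prod_{j\le n}J_j^{-1}$$
is a supermartingale. Its initial value is bounded, since $A_0$ takes finitely many values.

If there are at least $(1-4\varepsilon)N$ contracting times, then
$$\prod_{j<N}c_j\le8^{-N}(8\Theta)^{4\varepsilon N}\le4^{-N}.$$
Since $F\ge1$, Markov's inequality bounds the probability of this event by $C4^{-N}\prod J_j$.

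By (4.1), the sum of $\prod J_j$ over all codes is at most
$$C_r\exp\Big(C'\gamma N\big(L+\log\tfrac1r+\log\tfrac1\gamma\big)\Big),$$
where $C'$ does not depend on $r$. Since $\gamma=\sqrt r$, this is at most $C_r2^N$ for small $r$. ∎

The set $Z_{N,j_0}$ is a union of dyadic intervals of length $2^{-j_0-N\ell}$, and by the lemma there are $O(2^{(\ell-1)N})$ of them. Hence the set of $s$ lying in infinitely many $Z_{N,j_0}$ has Hausdorff dimension at most $1-1/\ell$.

### 4.2. Proof of Theorem 4.1

We first control visits to the cusp. Choose $\psi\in C_c(\mathcal M)$ with values in $[0,1]$, vanishing where $\operatorname{sys}\le Pr$ and equal to one where $\operatorname{sys}\ge2Pr$. By (1.2), $\int\psi\,d\nu\ge1-\gamma/20$ when $r$ is small. Fix such an $r$ for which Lemma 4.2 also holds.

If $\operatorname{sys}(A_n\omega)<r$, then by (2.1) the function $\psi(g_\tau u_s\omega)$ vanishes on $[t_n,t_n+L]$. So Theorem 1.2 shows that, outside a set of dimension less than one, for large $N$ and every phase,
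$$\#\{n\le N:\operatorname{sys}(A_n\omega)<r\}\le\gamma N/4.\tag{4.2}$$

Take $s$ outside this set, outside the set of Corollary 2.2(b), and lying in only finitely many $Z_{N,j_0}$. Let $T$ be large, and put $N=\lfloor T/L\rfloor-2$. By Corollary 2.2(b), there is a phase for which $A_n\omega\in K$ for at least $(1-2\varepsilon)N$ values $n<N$.

Put $\gamma_1=\gamma/5$ and $\varepsilon_0=\min(\varepsilon_*,r/(2P))$. Let $x=\xi\operatorname{Im}\omega$, with $\xi$ as in the theorem. Then $|\log|\xi||\le\gamma NL/4$ and $\|x\|_{A_n}=|\xi|e^{t_n}$.

Call $n\in\{1,\dots,N\}$ *near* if $\operatorname{sys}(A_n\omega)\ge r$ and $\|x-m\|_{A_n}<\varepsilon_0$ for some nonzero $m\in\Lambda$. By (1.1) this $m$ is unique; denote it by $m(n)$. We claim that more than $\gamma N$ times are not near.

Suppose otherwise, and let $\mathcal N$ be the set of near times. If $n^-<n$ are successive elements of $\mathcal N$, then
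$$\|m(n)-m(n^-)\|_{A_n}\le\varepsilon_0\big(1+P^{\,n-n^-}\big).$$
When $n^-=n-1$ the right side is less than $r$, so $m(n)=m(n^-)$. Otherwise it is at most $R_n$. At the first near time we also have $\|m(n)\|_{A_n}\le R_n$. At any near time, (1.1) and a packing argument show that at most $(3R_n/r)^b$ lattice vectors have norm at most $R_n$.

Hence some code has $m_n=m(n)$ for all $n\in\mathcal N$. Since $x\in E$, we have $\|\bar m_n\|_{A_n}<\varepsilon_*$ at these times. So every near time $n<N$ with $A_n\omega\in K$ is contracting. There are at least $(1-2\varepsilon-\gamma)N-1\ge(1-4\varepsilon)N$ such times. Thus $s\in Z_{N,j_0}$, a contradiction which proves the claim.

Discard the times counted in (4.2), and the times $n<\gamma N/4$. At least $\gamma N/2$ times that are not near remain. At each of them $\|x\|_{A_n}\ge1$, so $\operatorname{dist}_{A_n\omega}(x,\Lambda)\ge\varepsilon_0$. By (2.1) and (H1), the distance at $g_\tau u_s\omega$ is at least $\varepsilon_1=\varepsilon_0/P$ for all $\tau\in[t_n,t_n+L]$. These intervals lie in $[0,T]$ and have total length at least $\gamma NL/2\ge\gamma_1T$. ∎

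## 5. Twisted ergodic integrals

In this section we prove Theorem 0.1. The passage from Theorem 4.1 to (0.1) is a quantitative Veech criterion. Other versions appear in [BS2, Fo2]; we give a direct proof.

### 5.1. Cancellation between returns

Call two vertical segments *adjacent* if they are the vertical sides of an embedded flat rectangle, possibly degenerate, of width at most one and containing no singularity. The following lemma is proved in Appendix A.

**Lemma 5.1.** *Given $\gamma',\varepsilon_1>0$, there are $R,\rho,c>0$ and a compact set $K'\subset\mathcal M$, whose interior has measure greater than $1-\gamma'$, such that on every $\omega'\in K'$:*

*(a) any two nonsingular vertical segments of length $R$ contain adjacent subsegments of length $2\rho$;*

*(b) if $\operatorname{dist}_{\omega'}(\xi'\operatorname{Im}\omega',\Lambda)\ge\varepsilon_1$, then every nonsingular vertical segment of length $R$ contains two disjoint adjacent subsegments of length $2\rho$, whose starting times differ by a number $\Delta$ with $|1+e^{2\pi i\xi'\Delta}|\le2-c$.*

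### 5.2. Proof that (1) implies (2)

Up to a constant change of speed, every directional flow is the vertical flow of $u_sr_{k\pi/4}\omega$ for some $s\in[0,1)$ and some integer $k$. So it suffices to treat the vertical flow $\phi_t$ of $u_s\omega$.

Apply Lemma 5.1 with $\gamma'=\gamma_1/4$. Discard the exceptional set of Theorem 4.1. By Theorem 1.2 we may also assume that, for large $T$, the geodesic $g_\tau u_s\omega$ spends at most $\gamma_1T/2$ of the interval $[0,T]$ outside $K'$.

Let $f$ be real, of mean zero, with $\|f\|_{\rm Lip}=1$. Write
$$M_Yf(p)=\frac1Y\int_0^Ye^{-2\pi i\xi t}f(\phi_tp)\,dt .$$
Suprema are taken over points with nonsingular forward orbit. It suffices to treat large $Y$. Put $T=\frac12\log Y$.

*Middle frequencies.* Suppose $e^{-\gamma_1T}\le|\xi|\le e^{\gamma_1T}$. Fix $D\ge1$ with $2Re^{-D}\le\rho$. The times $\tau\le T$ at which $g_\tau u_s\omega\in K'$ and the inequality of Theorem 4.1 holds have measure at least $\gamma_1T/2$. Among them choose $\tau_1<\dots<\tau_n$ with
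$$\tau_1\ge D,\qquad\tau_{j+1}-\tau_j\ge D,\qquad n\ge\gamma_1T/(4D).$$

Put $f_0=f$ and $f_j=M_{Re^{\tau_j}}f_{j-1}$. Then $f_{j-1}(p)$ is an average of $e^{-2\pi i\xi t}f(\phi_tp)$ against a fixed probability measure on $[0,\rho e^{\tau_j}]$.

Apply Lemma 5.1(b) on $g_{\tau_j}u_s\omega$, with $\xi'=e^{\tau_j}\xi$, to the orbit segment defining $f_j(p)$. On $u_s\omega$ the resulting rectangle has height $2\rho e^{\tau_j}$ and width at most $e^{-\tau_j}$. So the values of $f_{j-1}$ at corresponding points of the lower halves of its two sides differ by at most $e^{-\tau_j}$. Pairing these two halves in the integral gives
$$\|f_j\|_\infty\le(1-c\rho/R)\,\|f_{j-1}\|_\infty+e^{-\tau_j}.$$
Since $\tau_j\ge j$, it follows that $\|f_n\|_\infty\le Ce^{-c'T}$, with $C,c'>0$ independent of $s$ and $\xi$.

Finally, $f_n$ is an average of the functions $e^{-2\pi i\xi t}f\circ\phi_t$ with $0\le t\le2Re^T$. Hence $\|M_Yf-M_Yf_n\|_\infty\le4Re^T/Y$. This proves (0.1) in the middle range.

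*Low frequencies.* For $\xi=0$ repeat the construction, requiring only that $g_{\tau_j}u_s\omega\in K'$. Compare two orbits by means of Lemma 5.1(a). This gives
$$\operatorname{osc}f_j\le(1-\rho/R)\operatorname{osc}f_{j-1}+e^{-\tau_j}.$$
Since $f_n$ has mean zero, (0.1) follows for $\xi=0$.

If $|\xi|\le Y^{-\gamma_1/2}$, cut $[0,Y]$ into intervals of length about $Y^{\gamma_1/4}$. On each one the exponential is constant up to $O(Y^{-\gamma_1/4})$, so the case $\xi=0$ applies.

*High frequencies.* If $|\xi|\ge Y^{\gamma_1/2}$, integration by parts gives $\|M_Yf\|_\infty\le C/|\xi|$.

The smallest of the exponents obtained serves as $\alpha$. ∎

### 5.3. Proof that (2) implies (3)

Let $\sigma_f$ be the spectral measure of $f$, and write $M_Y^\xi$ to display the frequency. By Fubini's theorem,
$$\frac1Y\int_0^Y|\langle f\circ\phi_t,f\rangle|^2dt=\int\langle M_Y^\xi f,f\rangle\,d\sigma_f(\xi)\le\|f\|_2^3\,\sup_\xi\|M^\xi_Yf\|_2 .$$
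So (0.1) implies (0.2). The spectral theorem also gives
$$\sigma_f\big([\xi-\tfrac1{4Y},\,\xi+\tfrac1{4Y}]\big)\le4\|M_Y^\xi f\|_2^2,$$
which is the Hölder estimate stated in the Introduction. ∎

### 5.4. Proof that (3) implies (1)

Let $m$ be a nonzero integral class. Represent $m^E$ by a constant combination of $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. Represent $\bar m$ by a closed form that vanishes near the singularities and is pointwise bounded by $C\|\bar m\|$. Integrating the sum and exponentiating gives a map $u:X\to\mathsf U(1)$ with $\|u\|_{\rm Lip}\le C\|m\|$. For some $\xi$ it satisfies
$$|u\circ\phi^\theta_t-e^{2\pi i\xi t}u|\le Ct\|\bar m\|.$$

Let $f=u-\int u$. Since $m\ne0$, the map $u$ is surjective, so $\sup|f|\ge1$. The Lipschitz bound then gives $\|f\|_2\ge c/\|m\|$. Projecting the last display to functions of mean zero, we find
$$|\langle f\circ\phi^\theta_t,f\rangle|\ge\tfrac12\|f\|_2^2\qquad\text{for }0\le t\le Y_m=\frac{c'}{\|m\|\,\|\bar m\|}.$$
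Comparison with (0.2) yields $Y_m\le C\|m\|^{8/\alpha}$. In particular $\bar m\neq0$, and $\|\bar m\|\ge c''\|m\|^{-1-8/\alpha}$. This completes the proof of Theorem 0.1. ∎

## 6. Rational billiards

It remains to verify the Diophantine condition in the examples.

**Lemma 6.1.** *A translation surface is Diophantine if it has an affine automorphism whose derivative has irrational trace. It is also Diophantine if $E$ is defined over a number field and contains no nonzero integral class.*

*Proof.* Let $\Psi$ be such an automorphism, with trace $\vartheta$. The integral operator $\mathsf Q=\Psi^*+(\Psi^*)^{-1}$ acts on $E$ as multiplication by $\vartheta$. So $\vartheta$ is algebraic, and
$$\operatorname{dist}(m,E)\ge c\,\|\mathsf Qm-\vartheta m\|.$$
Choose a nonzero coordinate $m_j$ of $m$ in an integral basis. Liouville's inequality bounds $|(\mathsf Qm)_j-\vartheta m_j|$ below by a fixed negative power of $\|m\|$.

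In the second case, the coordinates of $\bar m$ are linear forms in $m$ with algebraic coefficients, and they do not all vanish. Liouville's inequality applies again. ∎

*Proof of Theorem 0.2.* Let the linear parts of the reflections in the sides of a rational polygon generate a dihedral group of order $2k$. All the angles are multiples of $\pi/k$. So in case (1), $k$ divides neither $4$ nor $6$. The rotation by $2\pi/k$ acts on the unfolding with trace $2\cos(2\pi/k)$, which is then irrational.

A non-arithmetic Veech surface has trace field different from $\mathbb Q$ [GJ], and the regular polygons in (2) unfold to such surfaces [V2].

In case (3), a nonzero integral class in $E$ would give an eigenfunction in every direction, as in §5.4. In all three cases, Lemma 6.1 and Theorem 0.1 apply.

Now consider L-shaped tables. The plane $E$ depends continuously on the side lengths. For each $n$, the condition
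$$\operatorname{dist}(m,E)<n^{-1}\|m\|^{-n}\quad\text{for some nonzero integral } m$$
is open, and it holds for tables with rational sides. So a generic table is not Diophantine.

A generic table also has two incommensurable horizontal widths and two incommensurable vertical heights. Evaluating on the corresponding closed orbits shows that $E$ contains no nonzero integral class. The last assertion follows from [ACF] and Theorem 0.1. ∎

**Remark 6.2.** Part (1) covers every rational triangle except the four with angles proportional to $(1,1,1)$, $(1,1,2)$, $(1,2,3)$ and $(1,1,4)$. These unfold to tori or torus covers and are weakly mixing in no direction.

**Remark 6.3.** The proof does not give an explicit value of $\alpha$, nor an explicit bound for the dimension of the exceptional set.

## Appendix A. Returns of vertical segments

We prove Lemma 5.1. By compactness it suffices to find the constants in a neighborhood of almost every $\omega'\in\mathcal M$. Almost every $\omega'$ has no vertical saddle connection, and then every infinite vertical half-orbit is dense [Ke].

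Choose loops avoiding the singularities which form a basis of $H_1(X;\mathbb Z)$. For small $\rho\le1/10$, divide each loop into $M$ arcs of length less than $\rho$. Arrange that each division point is the center of an embedded nonsingular square of side $10\rho$, with horizontal and vertical sides. These data persist on nearby surfaces.

For some $R$ and some neighborhood of $\omega'$, every nonsingular vertical segment of length $R-20\rho$ passes within $\rho$ of every division point. Otherwise there would be longer and longer segments, on surfaces converging to $\omega'$, that avoid one such ball. Points near their midpoints would accumulate at a regular point. One half-orbit of that point is infinite, hence dense, and the segments follow it for any fixed time. This is a contradiction.

Two segments passing within $\rho$ of the same division point contain adjacent subsegments of length $2\rho$ in its square. This proves (a).

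For (b), fix a basis loop $z$ with division points $q_0,\dots,q_M=q_0$. Let the given segment pass within $\rho$ of $q_j$ at time $t_j\in[10\rho,R-10\rho]$, with $t_M=t_0$. Its points at times $t_j$ and $t_{j+1}$ both lie in the square around $q_j$. Let $y_j$ be the vertical displacement from the first point to the second, and put
$$\Delta_j=t_{j+1}-y_j-t_j.$$
The subsegments of length $2\rho$ starting at times $t_j$ and $t_j+\Delta_j$ are adjacent, and they are disjoint unless $\Delta_j=0$. Summing over $j$ gives
$$\sum_j\Delta_j=-\int_z\operatorname{Im}\omega'.$$

Suppose that, for all the basis loops, every $\xi'\Delta_j$ is within $\eta$ of an integer. Then $\xi'\operatorname{Im}\omega'$ is within $CM\eta$ of an integral class. Since $W$ is rational, the integral classes outside $W$ stay at a locally uniform positive distance from $W$. So for small $\eta$ this class lies in $\Lambda$.

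For $\eta$ small in terms of $\varepsilon_1$, this contradicts the hypothesis of (b). Hence some $\xi'\Delta_j$ is at distance at least $\eta$ from $\mathbb Z$, which proves (b). ∎
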